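\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{KSC}{Kawaguchi--Silverman Conjecture}

\title{The Kawaguchi--Silverman Conjecture\\ Outside a Sparse Set}
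\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the set of points of small arithmetic degree for every surjective endomorphism of a normal projective variety over $\Qbar$. Those of degree at most $e$ and logarithmic height at most $T$ lie on subvarieties of small dynamical degree, whose total degree is polynomial in $e$ and $T$. We prove a related bound for every dominant rational map. As an application, the equality predicted by Kawaguchi and Silverman holds for almost all points, for every endomorphism and in every dimension. The proof constructs auxiliary hypersurfaces from a single iterate and uses no classification of varieties.
\end{abstract}

\section{Introduction}

Let $X\subset\PP^M$ be a normal projective variety over $\Qbar$, with hyperplane class $H$ and absolute logarithmic height $h$, and put $h^+=\max\{h,1\}$. A dominant rational map $f\colon X\dashrightarrow X$ has a \emph{dynamical degree}, and a point $x$ with well-defined orbit has an \emph{arithmetic degree}:
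\[
\lambda_1(f)\coloneqq\lim_{n\to\infty}\bigl((f^n)^*H\cdot H^{\dim X-1}\bigr)^{1/n},
\qquad
\alpha_f(x)\coloneqq\lim_{n\to\infty}h^+\bigl(f^n(x)\bigr)^{1/n}.
\]
The second limit exists when $f$ is a morphism \cite{KSb}, and it never exceeds the first \cite{Mat}. Points of bounded degree with $\alpha_f(x)<\lambda_1(f)$ are expected to be rare, and to occur for geometric reasons. This paper proves a quantitative form of that expectation, with no hypothesis on the geometry of $X$.

Suppose first that $f$ is a surjective endomorphism. For a subvariety $Y\subset X$ of positive dimension, invariant or not, set
\[
\lambda_1(f,Y)\coloneqq\limsup_{n\to\infty}\bigl((f^n)^*H\cdot H^{\dim Y-1}\cdot Y\bigr)^{1/n}.
\]
If $Y$ is a point, set $\lambda_1(f,Y)=1$. The \emph{degree} of a point $x$ is $[\QQ(x):\QQ]$.

\begin{theorem}\label{intro:main1}
Let $f$ be a surjective endomorphism of $X$ and let $\alpha\geq1$. There is a constant $C$ with the following property. For all $e,T\geq2$, the points $x\in X(\Qbar)$ of degree at most $e$ with $h(x)\leq T$ and $\alpha_f(x)\leq\alpha$ lie on subvarieties $Y_1,\dots,Y_k$ such that
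\[
\lambda_1(f,Y_i)\leq\alpha\ \text{ for all }i,\qquad\text{and}\qquad \sum_{i}\deg Y_i\leq(eT)^C .
\]
\end{theorem}

The bound is a power of the logarithm of the multiplicative height. By comparison, the number of rational points of $\PP^M$ with $h\leq T$ is exponential in $T$.

For rational maps we measure a slowly growing orbit by the constant in its growth rate.

\begin{theorem}\label{intro:main2}
Let $f\colon X\dashrightarrow X$ be a dominant rational map and let $1\leq\beta<\lambda_1(f)$. There is a constant $C$ such that, for all $e,T\geq2$, the points of degree at most $e$ whose orbit is well defined and satisfies
\[
h\bigl(f^n(x)\bigr)\leq\beta^nT\qquad\text{for all }n\geq0
\]
lie on a proper closed subset of $X$ of degree at most $(eT)^C$.
\end{theorem}

Every point with $\alpha_f(x)<\beta$ satisfies this condition for some $T$. For endomorphisms, and for the maps in Corollary~\ref{intro:cor2}, we show that one may take $T=O(h^+(x))$. We do not know this for a general rational map.

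Polynomial bounds for small points of an \emph{ample} canonical height go back to Masser \cite{Mas} for abelian varieties and Baker \cite{Bak} for $\PP^1$; see also Yap \cite{Yap}. In our setting the relevant eigendivisor need not be big, and for a rational map there need be no eigendivisor on $X$ at all.

\subsection{Applications to the Kawaguchi--Silverman conjecture}

\begin{KSC}[{\cite[Conjecture 6]{KSa}}]
If the orbit of $x\in X(\Qbar)$ is well defined and Zariski dense, then $\alpha_f(x)$ exists and equals $\lambda_1(f)$.
\end{KSC}

For endomorphisms, Matsuzawa, Meng, Shibata and Zhang \cite{MMSZ} make the stronger \emph{small arithmetic non-density} conjecture: the points of bounded degree with $\alpha_f(x)<\lambda_1(f)$ are not Zariski dense. Thus they should lie on a proper closed set whose degree does not depend on $T$. Theorem~\ref{intro:main1} gives one of degree $T^C$.

We do not prove either conjecture, because our bounds leave room for individual exceptional orbits. We do obtain the predicted equality for almost all points.

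\begin{corollary}\label{intro:cor1}
Let $f$ be a surjective endomorphism of $X$, and let $d=\dim X$.
\begin{enumerate}
\item[(a)] Let $p\colon X\to\PP^d$ be a finite linear projection. Of the $\asymp B^{d+1}$ points $u\in\PP^d(\QQ)$ of multiplicative height at most $B$, all but $O(B^d(\log B)^C)$ satisfy $\alpha_f(x)=\lambda_1(f)$ for every $x\in p^{-1}(u)$.
\item[(b)] Let $W$ be the Zariski closure of the union of the curves $Y$ with $\lambda_1(f,Y)<\lambda_1(f)$. At most $(eT)^C$ points of $X\setminus W$ of degree at most $e$ and height at most $T$ have $\alpha_f(x)\neq\lambda_1(f)$.
\end{enumerate}
\end{corollary}

The conjecture is known for endomorphisms of smooth projective surfaces \cite{MSS}, for klt varieties with an int-amplified endomorphism \cite{MZ}, and, by work of Nasserden and Zotine \cite{NZ} building on \cite{LS}, for projective bundles on curves. These proofs depend on the structure of the variety. Less is known for arbitrary $X$. Song, Xie and Yang \cite{SXY} show that the arithmetic degree of a dense orbit of an endomorphism is a ratio of consecutive dynamical degrees. Points with $\alpha_f(x)=\lambda_1(f)$ exist for endomorphisms \cite{MSS} and are Zariski dense \cite{SS}. For rational maps, Matsuzawa and Xie \cite{MX} show that points of nearly maximal arithmetic degree are dense in the adelic topology. These last three results construct good points, whereas ours bound the set of bad ones.

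Nasserden and Zotine suggest dominant rational maps of projective bundles as a next case to study. When the degree on the fibres is at most the dynamical degree on the base, the conjecture reduces to the base. In the other case we have the following result, which assumes nothing about the conjecture on the base and allows degenerate fibres.

\begin{corollary}\label{intro:cor2}
Let $\pi\colon\PP(\E)\to Y$ be a projective bundle on a smooth projective variety over $\Qbar$. Let $f$ and $g$ be dominant rational self-maps of $\PP(\E)$ and $Y$ with $\pi\circ f=g\circ\pi$. Suppose that $f$ is a morphism over a dense open set $U\subset Y$, given on the fibres by forms of degree $q>\lambda_1(g)$. There is a constant $C$ such that, for all $e,T\geq2$, there is a closed set $Z\subsetneq\PP(\E)$ of degree at most $(eT)^C$ with the following property. Every $x\notin Z$ of degree at most $e$ and height at most $T$, whose orbit stays in $\pi^{-1}(U)$, satisfies $\alpha_f(x)=\lambda_1(f)$.
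\end{corollary}

Removing the dependence on $T$ appears difficult even when $g$ is the identity. The corresponding non-density statement for families of polarized endomorphisms is equivalent to the Morton--Silverman uniform boundedness conjecture \cite{MMSZ}.

\subsection*{Proof Strategy}

Let $Y$ be a subvariety of dimension $r$ on which the degrees of the iterates grow faster than the heights of the points under consideration. Choose a finite projection $z\colon Y\to\PP^r$ and a coordinate $w$ of $f^n$, with $n$ of size $\log(eT\deg Y)$. The algebraic relation between $z$ and $w$ has very large degree in $z$, although $w$ has comparatively small height at our points. Forms in $z$ and $w$ of smaller degree in $z$ are therefore linearly independent on $Y$, and they take values of controlled height. The pigeonhole principle gives such a form that is extremely small on a piece of $Y(\CC)$. By Liouville's inequality it vanishes at all of our points in that piece.

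This is a form of the method of Bombieri and Pila \cite{BP}. Coordinates of unequal size were used by Heath-Brown \cite{HB}, Yomdin--Gromov parametrizations of varieties by Marmon \cite{Mar}, and the pigeonhole principle in place of a determinant by Wilkie \cite{Wil}. The closest earlier statement is the covering theorem for rational points of Binyamini and Novikov \cite[Section 1.4]{BN}, and their parametrization theorem is our main external tool. In Section~\ref{sec:aux} we prove a version that compares two different heights and is polynomial in the degree of the point.

In Section~\ref{sec:rational} we cut down repeatedly, choosing a new iterate for each component. Section~\ref{sec:endo} shows that, for an endomorphism, logarithmically many iterates suffice to detect the dynamical degree of any subvariety. Section~\ref{sec:examples} contains examples.

\section{Preliminaries}

We fix $\Qbar\subset\CC$. Varieties are irreducible, and $e$ always denotes an integer. The degree of a closed set $Z\subset\PP^M$ is the sum of the degrees of its components, in all dimensions. We use B\'ezout's inequality $\deg(Z\cap Z')\leq\deg Z\cdot\deg Z'$; see \cite[Example 12.3.1]{Ful}.

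Two elementary facts on heights are needed; see \cite[Chapter 1]{BG}. Liouville's inequality says that a nonzero algebraic number $\xi$ of degree at most $e$ satisfies
\begin{equation}\label{eq:liouville}
\log|\xi|\geq-e\,h(\xi).
\end{equation}
Next, let $G$ be an integral form of bidegree $(a,m)$ on $\PP^r\times\PP^1$, and let $\|G\|_1$ be the sum of the absolute values of its coefficients. If $z$ and $w$ are each scaled to have a coordinate equal to $1$, then
\begin{equation}\label{eq:value}
h\bigl(G(z,w)\bigr)\leq\log\|G\|_1+a\,h(z)+m\,h(w).
\end{equation}

\begin{defn}\label{def:deg1}
Let $Y\subset\PP^M$ be a variety of dimension $r\geq1$, and let $\varphi=[\varphi_0:\dots:\varphi_M]$ be a tuple of forms of degree $D$, not all vanishing on $Y$. Renumber so that $\varphi_0$ does not vanish on $Y$, and put $w_j=\varphi_j/\varphi_0$. We define
\[
\deg_1(\varphi|_Y)\coloneqq\max\{0,-\dv w_1,\dots,-\dv w_M\}\cdot H^{r-1},
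\]
where the maximum is taken coefficientwise among Weil divisors on the normalization of $Y$.
\end{defn}

This is the degree of the pullback of a hyperplane, so it depends only on the rational map $\varphi|_Y$. It is at most $D\deg Y$, and for a morphism it equals $\varphi^*H\cdot H^{r-1}\cdot Y$.

For a dominant rational map $f\colon X\dashrightarrow X$, let $X_f\subset X(\Qbar)$ be the set of points whose orbit avoids the indeterminacy locus. The domain of $f$ is covered by finitely many open sets, on each of which $f$ is given by forms without a common zero. Fix a bound $D\geq2$ for their degrees. Composing these tuples along an orbit shows the following.
\begin{equation}\label{eq:tuple}
\parbox{0.85\textwidth}{For each $x\in X_f$ and $n\geq0$, the map $f^n$ is represented by a tuple of forms of degree at most $D^n$ that does not vanish at $x$.}\tag{$\ast$}
\end{equation}
Such a tuple computes $f^n$ at every point of $X_f$ where it does not vanish. If $Y\subset X$ has positive dimension and meets $X_f$, we put
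\[
d_n(Y)\coloneqq\deg_1(f^n|_Y)\leq D^n\deg Y .
\]

\subsection*{Smooth parametrization}

We use the following polynomial version of the Yomdin--Gromov algebraic lemma.

\begin{theorem}[{\cite[Theorem 1]{BN}}]\label{thm:BN}
Let $\Sigma\subset[0,1]^k$ be a semialgebraic set of dimension $\mu$, defined by conditions $p_j=0$ or $p_j<0$ with $\sum\deg p_j=b$. For every integer $\tau\geq1$, the set $\Sigma$ is covered by the images of at most $\operatorname{poly}_k(b)\,\tau^\mu$ maps $\psi\colon(0,1)^\mu\to\Sigma$ of class $C^\tau$ satisfying
\[
|\partial^\kappa\psi|\leq\kappa!\qquad\text{for all multi-indices }\kappa\text{ with }|\kappa|\leq\tau .
\]
Here $\operatorname{poly}_k$ is a polynomial depending only on $k$.
\end{theorem}

The bound does not involve the coefficients of the $p_j$. For this reason we never have to control the heights or the fields of definition of the subvarieties that appear in our induction.

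\section{Auxiliary Hypersurfaces}\label{sec:aux}

No dynamics is involved in this section. We show that if a map has large degree on $Y$, then the points whose height it increases by a much smaller factor lie on a divisor of controlled degree. We begin with hypersurfaces in $\PP^r\times\PP^1$.

\begin{lemma}\label{lem:key}
For each $r\geq1$ there is a constant $c$ with the following property. Let $V\subset\PP^r\times\PP^1$ be defined by an irreducible form $F$ of bidegree $(\delta_1,\delta_2)$ over $\Qbar$, and put $\delta=\delta_1+\delta_2$. Let $e,T\geq2$ and $\rho\geq1$ satisfy $\delta_1>(eT)^c\rho$. Then there is a form of total degree at most $\delta^c$, not divisible by $F$, that vanishes at every $(z,w)\in V(\Qbar)$ with
\begin{equation}\label{eq:points}
[\QQ(z,w):\QQ]\leq e,\qquad h(z)\leq T,\qquad h(w)\leq\rho T .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Parameters.} Set
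\[
u=(16r+53)\,e\lceil T\rceil,\qquad m=12e\,r!\,u^r,\qquad a=\lceil m\rho\rceil,\qquad\tau=au,
\]
\[
A=\lfloor2^{\tau/(2e)}\rfloor,\qquad\Lambda=2^{(4r+9)a}.
\]
If $c$ is large in terms of $r$, the hypothesis gives $a<\delta_1$. Hence no nonzero form of bidegree $(a,m)$ is divisible by $F$. We also have $r\leq u\leq m\leq a$, so $\tau\leq\delta^2$. The number $N=\binom{a+r}{r}(m+1)$ of monomials of bidegree $(a,m)$ satisfies
\begin{equation}\label{eq:N}
12e\,\tau^r=\frac{a^rm}{r!}\leq N\leq2^{3a}.
\end{equation}

\emph{Charts.} The singular points of $V$ are zeros of a nonzero partial derivative of $F$, and this derivative is not divisible by $F$. It remains to treat the smooth points.

Cover $\PP^r(\CC)\times\PP^1(\CC)$ by the $2(r+1)$ polydiscs in which one $z$-coordinate and one $w$-coordinate equal $1$, and the others have modulus less than $2$. In each polydisc, the smooth points of $V$ form a semialgebraic subset of $[-2,2]^{2r+2}$. It is empty or of dimension $2r$, and it is defined by conditions of total degree $O_r(\delta)$. Rescale and apply Theorem~\ref{thm:BN}. This covers the set by $\delta^{O_r(1)}$ maps $\psi$ defined on $(0,1)^{2r}$, whose complex coordinate functions $\psi_i$ satisfy $|\partial^\kappa\psi_i|\leq8\,\kappa!$ for $|\kappa|\leq\tau$. Divide $(0,1)^{2r}$ into $(4r)^{2r}$ cubes of side $1/(4r)$.

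Fix one map $\psi$ and one cube $Q$, with centre $t_0$. We will find a nonzero form of bidegree $(a,m)$ that vanishes at all points of $\psi(Q)$ satisfying \eqref{eq:points}. The product of these forms and the partial derivative above then has degree $\delta^{O_r(1)}$, and it is not divisible by the irreducible form $F$. This proves the lemma.

\emph{Taylor expansion.} Let $G$ be a form of bidegree $(a,m)$ with coefficients of modulus at most $A$, dehomogenized in the chosen polydisc. Each of its monomials is a product of at most $2a$ coordinates. Up to order $\tau$, the Taylor series of such a monomial composed with $\psi$, at any point, is majorized by
\[
\Bigl(8\prod_{i=1}^{2r}(1-t_i)^{-1}\Bigr)^{2a}.
\]
Evaluating at $t_i=1/2$ shows that the coefficient of $t^\kappa$ in this series is at most $2^{(4r+6)a}2^{|\kappa|}$. By \eqref{eq:N},
\[
|\partial^\kappa(G\circ\psi)|\leq A\Lambda\,2^{|\kappa|}\kappa!\qquad\text{for }|\kappa|\leq\tau .
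\]
Let $J(G)$ be the Taylor polynomial of $G\circ\psi$ at $t_0$, of degree less than $\tau$, and let $\|\cdot\|$ be the supremum norm on $Q$. There are at most $(2r)^\tau$ multi-indices of length $\tau$, and each coordinate on $Q$ is within $1/(8r)$ of its value at $t_0$. Taylor's theorem therefore gives
\begin{equation}\label{eq:taylor}
\|G\circ\psi-J(G)\|\leq A\Lambda\,2^{-\tau},\qquad\|J(G)\|\leq2A\Lambda .
\end{equation}

\emph{Pigeonhole.} The map $J$ is defined and $\CC$-linear on the space of all complex forms of bidegree $(a,m)$. Let $\mathfrak m$ be the maximal ideal of the local ring $\OO$ of $V_\CC$ at $\psi(t_0)$. If $G\in\mathfrak m^\tau$, then $G\circ\psi$ vanishes to order $\tau$ at $t_0$, so $J(G)=0$. Since $\psi(t_0)$ is a smooth point, $\dim_\CC\OO/\mathfrak m^\tau\leq\tau^r$. Thus the image of $J$ has real dimension at most $2\tau^r$.

Consider a subset of the ball of radius $2A\Lambda$ in this image, with mutual distances greater than $2^{-\tau}$. By comparing volumes, it has at most
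\[
\bigl(1+4A\Lambda2^\tau\bigr)^{2\tau^r}\leq2^{6\tau^{r+1}}
\]
elements. Here we used $A\leq2^\tau$ and $5\Lambda\leq2^\tau$. On the other hand, by \eqref{eq:N} the number of forms with coefficients in $\{0,1,\dots,A\}$ is
\[
(A+1)^N>2^{\tau N/(2e)}\geq2^{6\tau^{r+1}} .
\]
So two distinct such forms have images under $J$ at distance at most $2^{-\tau}$. Their difference $G$ is a nonzero integral form with coefficients bounded by $A$. By \eqref{eq:taylor},
\begin{equation}\label{eq:small}
\|G\circ\psi\|\leq2A\Lambda\,2^{-\tau}.
\end{equation}

\emph{Vanishing.} Let $(z,w)\in\psi(Q)$ satisfy \eqref{eq:points}, and suppose that $G(z,w)\neq0$. This number has degree at most $e$. Since $m\rho\leq a$ and $N\leq\Lambda$, inequality \eqref{eq:value} bounds its height by $\log(A\Lambda)+2aT$. Combining \eqref{eq:liouville} with \eqref{eq:small} gives
\[
\tau\log2\leq(e+1)\log A+(e+1)\log(2\Lambda)+2eaT .
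\]
As $e\geq2$, the first term on the right is at most $\frac34\tau\log2$. The second is at most $2e(4r+10)a\log2$. Substituting $\tau=au$ and using $T\geq2$, we obtain
\[
u\leq8e(4r+10)+\frac{8eT}{\log2}\leq(16r+52)\,eT .
\]
This contradicts the choice of $u$. Hence $G(z,w)=0$.
\end{proof}

We now pass to an arbitrary map on an arbitrary variety.

\begin{proposition}\label{prop:cut}
There is a constant $C_0$, depending only on $M$, with the following property. Let $Y\subset\PP^M$ be a variety of positive dimension, and let $\varphi$ be a tuple of $M+1$ forms of degree $D$, not all vanishing on $Y$. Let $e,T\geq2$ and $\rho\geq1$ satisfy
\[
\deg_1(\varphi|_Y)\geq(eT\deg Y)^{C_0}\rho .
\]
Then there is a closed set $Z\subsetneq Y$ of degree at most $(2D\deg Y)^{C_0}$ that contains the common zeros of $\varphi$ on $Y$, as well as every other point $x\in Y(\Qbar)$ with
\[
[\QQ(x,\varphi(x)):\QQ]\leq e,\qquad h(x)\leq T,\qquad h(\varphi(x))\leq\rho T .
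\]
\end{proposition}

\begin{proof}
Let $r=\dim Y$. The grid $\{0,\dots,\deg Y\}^{M+1}$ is not covered by $\deg Y$ hyperplanes. We can therefore choose linear forms $\ell_0,\dots,\ell_r$ with coefficient vectors in this grid, so that each $\ell_i$ is not identically zero on any component of $Y\cap\{\ell_0=\dots=\ell_{i-1}=0\}$. They define a finite surjective morphism $\ell\colon Y\to\PP^r$ of degree $\deg Y$. If $h(x)\leq T$, then
\[
h(\ell(x))\leq T+\log\bigl((M+1)\deg Y\bigr)\leq T'\coloneqq(M+1)\,T\deg Y .
\]

Use the notation of Definition~\ref{def:deg1}. The divisor appearing there is at most the sum of the polar divisors of the $w_j$. Hence for some $j$ the polar divisor of $w=w_j$ has degree at least $\deg_1(\varphi|_Y)/M$. Let $V\subset\PP^r\times\PP^1$ be the closure of the image of $(\ell,w)$. It is a hypersurface, with an irreducible equation
\[
F=F_{\delta_2}(z)\,w^{\delta_2}+\dots+F_0(z),
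\]
where $\delta_2\geq1$, the $F_i$ are forms of degree $\delta_1$, and $F_{\delta_2}\neq0$.

We estimate $\delta_1$ and $\delta_2$. After a local trivialization of $H$, the function $F_{\delta_2}(\ell)\,w$ is integral over the local rings of $Y$, so it is regular on the normalization. The polar divisor of $w$ is thus bounded by the divisor of $F_{\delta_2}(\ell)$, which has degree $\delta_1\deg Y$. Therefore
\[
\delta_1\geq\frac{\deg_1(\varphi|_Y)}{M\deg Y}.
\]
In the other direction, $\delta_2$ is the number of points of $V$ over a general point of $\PP^r$, so $\delta_2\leq\deg Y$. Likewise, $\delta_1$ is the number of points of $V$ on the product of a general line with a general point of $\PP^1$. Each of these is the image of an isolated point in the intersection of $Y$ with $r-1$ hyperplanes and a hypersurface of degree $D$. So $\delta_1\leq D\deg Y$.

If $C_0$ is large in terms of $M$, then $\delta_1>(eT')^c\rho$, and Lemma~\ref{lem:key} applies with $T'$ in place of $T$. Let $G$ be the form it provides, and set
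\[
Z=Y\cap\bigl\{\varphi_0\cdot G(\ell_0,\dots,\ell_r;\varphi_0,\varphi_j)=0\bigr\}.
\]
Since $F$ does not divide $G$, we have $Z\neq Y$. By B\'ezout's inequality, $\deg Z\leq D\deg Y\,(1+(2D\deg Y)^c)$, which is of the required size. Finally, let $x$ be a point as in the statement with $\varphi_0(x)\neq0$. The point $(\ell(x),w(x))$ is defined over $\QQ(x,\varphi(x))$, and $h(w(x))\leq h(\varphi(x))\leq\rho T'$. So $G$ vanishes there, and $x\in Z$.
\end{proof}

\section{Slow Orbits of Rational Maps}\label{sec:rational}

In this section $f\colon X\dashrightarrow X$ is a dominant rational map. For $\beta\geq1$ we put
\[
S_\beta(e,T)\coloneqq\bigl\{x\in X_f:\ [\QQ(x):\QQ]\leq e\ \text{ and }\ h(f^n(x))\leq\beta^nT\text{ for all }n\geq0\bigr\}.
\]
Proposition~\ref{prop:cut} can be applied to any subvariety whose degree growth overtakes $\beta^n$ early enough. The next definition makes this precise.

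\begin{defn}\label{def:fast}
Let $\gamma>1$ and let $s\geq1$ be an integer. A subvariety $Y\subset X$ is \emph{$(\gamma,s)$-fast} if it has positive dimension, meets $X_f$, and satisfies
\[
\max_{0\leq j<s}d_{n+j}(Y)\geq\frac{\gamma^n}{(2\deg Y)^s}\qquad\text{for all }n\geq0 .
\]
\end{defn}

\begin{theorem}\label{thm:general}
Let $1\leq\beta<\gamma$ and $s\geq1$. There is a constant $C$ such that, for all $e,T\geq2$, the set $S_\beta(e,T)$ lies in a closed subset of $X$ of degree at most $(eT)^C$, none of whose components is $(\gamma,s)$-fast.
\end{theorem}

\begin{proof}
Let $K$ be a number field over which $X$ and $f$ are defined, and put $e'=e\,[K:\QQ]$. For $x\in S_\beta(e,T)$, the field $\QQ(x,f^n(x))$ has degree at most $e'$.

Let $Y$ be $(\gamma,s)$-fast, and let $n$ be the least nonnegative integer with
\[
(\gamma/\beta)^n\geq\beta^s(2\deg Y)^s(e'T\deg Y)^{C_0}.
\]
By Definition~\ref{def:fast}, there is an integer $k$ with $n\leq k<n+s$ and
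\[
d_k(Y)\geq(e'T\deg Y)^{C_0}\beta^k .
\]
By \eqref{eq:tuple}, the map $f^k$ is represented by a tuple $\varphi$ of degree at most $D^k$ that does not vanish identically on $Y$. Apply Proposition~\ref{prop:cut} to $\varphi$, with $e'$ in place of $e$ and $\rho=\beta^k$. Since $k=O(\log(eT\deg Y))$, we obtain a closed set $Y'$ with
\begin{equation}\label{eq:step}
S_\beta(e,T)\cap Y\subset Y'\subsetneq Y,\qquad\deg Y'\leq(eT\deg Y)^{C_1}.
\end{equation}
Here $C_1\geq1$ is independent of $Y$, $e$ and $T$.

Set $Z_0=X$. Obtain $Z_{i+1}$ from $Z_i$ by replacing each fast component $Y$ with $Y'$ and keeping the other components. Every $Z_i$ contains $S_\beta(e,T)$. Summing \eqref{eq:step} over the components gives $\deg Z_{i+1}\leq(eT\deg Z_i)^{C_1}$. By induction, the fast components of $Z_i$ have dimension at most $\dim X-i$. Hence $Z_{\dim X}$ has no fast component, and its degree is at most $(eT)^C$.
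\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main2}]
We may assume that $X_f$ is nonempty. Choose $\gamma$ with $\beta<\gamma<\lambda_1(f)$. We have $d_n(X)\geq1$ for all $n$, and $d_n(X)\geq\gamma^n$ for large $n$. So $X$ is $(\gamma,s)$-fast for some $s$, and the closed set of Theorem~\ref{thm:general} is different from $X$.
\end{proof}

\subsection{Projective bundles}

For the maps in Corollary~\ref{intro:cor2}, a canonical height in the style of Call and Silverman \cite{CS} shows that an orbit which is not of maximal growth is slow from the start.

\begin{proof}[Proof of Corollary~\ref{intro:cor2}]
The product formula \cite{DN} gives $\lambda_1(f)=\max\{q,\lambda_1(g)\}=q$. A change of projective embedding only affects $C$, so we embed $\PP(\E)$ in $\PP^M$ with linear fibres. Let $h_Y\geq1$ be an ample height on $Y$.

Suppose that $\Phi_y\colon\PP^r\to\PP^M$ is a family of morphisms, given by forms of degree $k$ whose coefficients are regular on an affine open subset of $Y$. Then
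\[
h(\Phi_y(z))=k\,h(z)+O(h_Y(y)).
\]
The upper bound follows from the triangle inequality, and the lower bound from the Nullstellensatz over the coordinate ring of the open set. Cover $U$ by finitely many affine open sets over which $\E$ is trivial and $f$ is given by such forms. Applying the estimate to the embedding, with $k=1$, and to $f$, with $k=q$, we get
\begin{equation}\label{eq:fibre}
h(f(x))=q\,h(x)+O\bigl(h_Y(\pi(x))\bigr)\qquad\text{for }x\in\pi^{-1}(U).
\end{equation}

Fix $\beta$ with $\lambda_1(g)<\beta<q$. The map $g$ is regular on $U$, because $\pi$ has local sections. By \cite[Theorem 1.4]{Mat}, we have $h_Y(g^n(y))=O(\beta^nh_Y(y))$, uniformly in $n\geq0$ and $y\in Y_g$. Let $x$ be a point whose orbit stays in $\pi^{-1}(U)$. Summing \eqref{eq:fibre} along the orbit shows that $\hat h(x)=\lim q^{-n}h(f^n(x))$ exists and that
\[
\bigl|h(f^n(x))-q^n\hat h(x)\bigr|\leq C_2\,\beta^nh^+(x),
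\]
with $C_2\geq1$ independent of $x$ and $n$. If $\hat h(x)>0$, then $\alpha_f(x)=q$. If $\hat h(x)=0$ and $x$ has degree at most $e$ and height at most $T$, then $x\in S_\beta(e,C_2T)$. The result now follows from Theorem~\ref{intro:main2}.
\end{proof}

\section{Surjective Endomorphisms}\label{sec:endo}

In this section $f$ is a surjective endomorphism of the normal projective variety $X$. To deduce Theorem~\ref{intro:main1} from Theorem~\ref{thm:general} we need two uniform estimates, one for heights and one for degrees.

Both come from a linear recurrence, as in \cite{KSb}. The N\'eron--Severi group of $X$ is finitely generated and $\Pic^0(X)$ is an abelian variety. On each of them, $f^*$ satisfies a monic integral polynomial. Let $P\in\ZZ[t]$ be the product of these polynomials, so that $P(f^*)=0$ on $\Pic(X)$. We write $\sigma$ for the shift on sequences, $(\sigma v)_n=v_{n+1}$.

\begin{lemma}\label{lem:heights}
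Let $1\leq\alpha<\beta$. There is a constant $C_3\geq1$ such that every $x\in X(\Qbar)$ with $\alpha_f(x)\leq\alpha$ satisfies $h(f^n(x))\leq C_3\,\beta^nh^+(x)$ for all $n\geq0$.
\end{lemma}

\begin{proof}
Put $b_n=h(f^n(x))$. Since $P(f^*)H\sim0$, the sequence $P(\sigma)b$ is bounded independently of $x$. Factor $P=P_1P_2$ over $\CC$ into monic polynomials, where the roots of $P_1$ have modulus greater than $\alpha$ and those of $P_2$ have modulus at most $\alpha$.

Suppose that $|\xi|>\alpha$ and that a sequence $v$ satisfies $\limsup|v_n|^{1/n}\leq\alpha$. Telescoping gives
\[
v_n=-\sum_{k\geq0}\xi^{-k-1}\bigl((\sigma-\xi)v\bigr)_{n+k}.
\]
So a bound $B$ for $(\sigma-\xi)v$ yields the bound $B/(|\xi|-1)$ for $v$. Every linear combination of shifts of $b$ satisfies the growth condition. Removing the linear factors of $P_1$ one at a time, we find that $P_2(\sigma)b$ is bounded independently of $x$.

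Thus $b$ solves a fixed linear recurrence with uniformly bounded inhomogeneous term, and all characteristic roots have modulus less than $\beta$. Its initial values are $O(h^+(x))$. Since $\beta>1$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:degrees}
Let $\alpha\geq1$. There are $\gamma>\alpha$ and $s\geq1$ such that every subvariety $Y\subset X$ with $\lambda_1(f,Y)>\alpha$ is $(\gamma,s)$-fast.
\end{lemma}

\begin{proof}
Choose $\gamma>\alpha$ so that no root of $P$ has modulus in the interval $(\alpha,\gamma)$. Let $Y$ satisfy $\lambda_1(f,Y)>\alpha$. The integers $d_n=d_n(Y)$ satisfy $P(\sigma)d=0$. Let $R$ be the monic polynomial of least degree with $R(\sigma)d=0$. It divides $P$, and it has a root $\xi$ with $|\xi|>\alpha$, because $\limsup d_n^{1/n}>\alpha$. Then $|\xi|\geq\gamma$.

Write $R=(t-\xi)R_1$ and put $v=R_1(\sigma)d$. We have $v_n=\xi^nv_0$, and $v_0\neq0$ by the minimality of $R$. Now $R_1$ is one of the finitely many monic divisors of $P$, so its coefficients are algebraic integers in the splitting field $L$ of $P$. Also $0\leq d_j\leq D^j\deg Y$. Hence $v_0$ is a nonzero algebraic integer of $L$, all of whose conjugates have modulus at most $C_4\deg Y$, where $C_4\geq1$ is independent of $Y$. Its norm has modulus at least $1$, so
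\[
|v_0|\geq(C_4\deg Y)^{-[L:\QQ]} .
\]
On the other hand, $\gamma^n|v_0|\leq|v_n|\leq C_5\max_{0\leq j<\deg P}d_{n+j}$, with $C_5$ independent of $Y$ and $n$. So $Y$ is $(\gamma,s)$-fast for a sufficiently large $s$ that does not depend on $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main1}]
Take $\gamma$ and $s$ from Lemma~\ref{lem:degrees}, and choose $\beta$ with $\alpha<\beta<\gamma$. By Lemma~\ref{lem:heights}, the points in question belong to $S_\beta(e,C_3T)$. By Theorem~\ref{thm:general}, they lie on a closed set of degree at most $(eT)^C$ with no $(\gamma,s)$-fast component. By Lemma~\ref{lem:degrees}, each component $Y_i$ satisfies $\lambda_1(f,Y_i)\leq\alpha$.
\end{proof}

\subsection{Kawaguchi--Silverman Conjecture}

\begin{proof}[Proof of Corollary~\ref{intro:cor1}]
There is nothing to prove if $\lambda_1(f)=1$. Otherwise, since $\alpha_f$ takes only finitely many values \cite{KSb}, there is $\alpha$ with $1\leq\alpha<\lambda_1(f)$ such that $\alpha_f(x)\neq\lambda_1(f)$ implies $\alpha_f(x)\leq\alpha$. Apply Theorem~\ref{intro:main1} with this $\alpha$. None of the $Y_i$ equals $X$.

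For (a), the points above the given $u$ have bounded degree and height at most $\log B+O(1)$. The exceptional $u$ therefore lie on $\bigcup p(Y_i)$, a proper closed subset of $\PP^d$ of degree $O((\log B)^C)$. This set lies on a hypersurface of no larger degree. A nonzero polynomial of degree $k$ in $d+1$ variables has at most $k(2B+1)^d$ integral zeros in $[-B,B]^{d+1}$, which gives the bound.

For (b), suppose that $\dim Y_i\geq1$. A general curve cut out on $Y_i$ by hyperplanes is irreducible and has the same sequence $d_n$ as $Y_i$. Such curves are dense in $Y_i$, so $Y_i\subset W$. The remaining $Y_i$ are points, and there are at most $(eT)^C$ of them.
\end{proof}

\section{Examples}\label{sec:examples}

The bound must grow at least like a power of $e$, and subvarieties of positive dimension cannot be avoided.

\begin{example}
Let $f(x,y)=(x^3,y^2)$ on $\PP^1\times\PP^1$, so that $\lambda_1(f)=3$. A point has $\alpha_f\leq2$ exactly when $x$ is $0$, $\infty$ or a root of unity. The curves with $\lambda_1(f,Y)\leq2$ are the fibres of the first projection. There are more than $e$ roots of unity of degree at most $e$, so more than $e$ subvarieties are needed in Theorem~\ref{intro:main1}. The fibre $x=1$ alone contains exponentially many rational points of height at most $T$.
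\end{example}

Theorem~\ref{thm:general} can also count individual points for maps that are not endomorphisms and are not presented as skew products.

\begin{example}
Let $f(x,y)=(y,\,y^2-x^3)$, viewed as a rational map of $\PP^2$. Its orbits in $\Aff^2$ are $f^n(y_0,y_1)=(y_n,y_{n+1})$, where
\[
y_{n+1}=y_n^2-y_{n-1}^3 .
\]
We have $\deg f^n=3\cdot2^{n-1}$ for $n\geq1$, so $\lambda_1(f)=2$. An integral orbit in which the square and the cube always nearly cancel would have arithmetic degree $3/2$, and we know of no way to exclude one. We claim that $\alpha_f=2$ for all but at most $(eT)^C$ points of $\Aff^2(\Qbar)$ of degree at most $e$ and height at most $T$.

We first consider heights. Suppose that $|y_n|\geq8$ and $|y_n|^2\geq2|y_{n-1}|^3$ at an archimedean place, for some $n\geq1$. Then $|y_{n+1}|\geq|y_n|^2/2$, and both inequalities hold again for $n+1$. At a non-archimedean place, the conditions $|y_n|>1$ and $|y_n|^2>|y_{n-1}|^3$ propagate in the same way. In either case the heights grow at least like $2^n$, so $\alpha_f=2$ by \cite{Mat}. If neither case ever occurs, summing over the places gives
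\[
h(y_n)\leq\tfrac32h(y_{n-1})+\log8\qquad\text{for all }n\geq1 .
\]
The exceptional points therefore lie in $S_{3/2}(e,C'T)$ for an absolute constant $C'$.

Next let $Y\subset\PP^2$ be a curve meeting $\Aff^2$. Fix a branch of $Y$ at infinity, and let $a_n$ be minus the order of $y_n$ along it, so that $\max\{a_0,a_1\}>0$. If $2a_j=3a_{j-1}$ for $1\leq j\leq k$, then $2^k$ divides $a_0$, and $0<a_0\leq\deg Y$. Hence there is a first index $n\geq1$ with $2a_n\neq3a_{n-1}$, and $2^{n-1}\leq\deg Y$. At this index $a_{n+1}=\max\{2a_n,3a_{n-1}\}>0$, and from then on the sequence doubles at each step. Since $f$ is finite on $\Aff^2$, we also have $d_k(Y)\geq1$ for all $k$. It follows that
\[
d_k(Y)\geq\frac{2^k}{4\deg Y}\qquad\text{for all }k\geq0 .
\]
So $Y$ is $(2,2)$-fast, and so is $\PP^2$. The closed set of Theorem~\ref{thm:general} therefore meets $\Aff^2$ in at most $(eT)^C$ points, which proves the claim.
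\end{example}

\end{document}
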